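# Steady gravity waves on deep water: spatial chaos near the extreme wave

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that steady irrotational gravity waves on water of infinite depth can be spatially chaotic, as predicted by Baesens and MacKay in 1992. Every bi-infinite sequence of two symbols is realized by the crest heights of a smooth wave, and all these waves have the same speed. In conformal variables the problem near Stokes' extreme wave reduces to a convolution equation for points on a logarithmic spiral, which we solve by renormalization.

*Keywords and Phrases*: water waves, spatial chaos, extreme wave, conformal mapping, Hilbert transform.

## 1. Introduction

A steady two-dimensional gravity wave on an irrotational flow of infinite depth, seen from a frame moving with its speed $c$, is described by

- a bounded function $\eta$, whose graph is the free surface of the fluid domain $\Omega=\{(X,Y):Y<\eta(X)\}$;
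- a stream function $\psi$ which satisfies

$$
\begin{aligned}
&\Delta\psi=0 &&\text{in }\Omega,\\
&\psi=0,\quad|\nabla\psi|^2+2gY=0 &&\text{on }Y=\eta(X),\\
&\nabla\psi\to(0,c) &&\text{uniformly as }Y\to-\infty .
\end{aligned}\tag{1.1}
$$

Here $g$ is the acceleration of gravity and $Y=0$ is the stagnation level. No periodicity is imposed, and we ask how irregular $\eta$ can be.

The classical solutions are the Stokes waves, which have one crest per period. Their family ends in the extreme wave, whose crests are corners of $120^\circ$ [To]. Periodic waves with unequal crests were computed in [CS, Zu], and the existence of subharmonic bifurcations was proved in [BDT]. Quasi-periodic waves were computed in [WZ]. Regarding $X$ as time, and assuming the existence of a centre manifold, Baesens and MacKay [BM] predicted that (1.1) also has chaotic solutions.

We prove this prediction. Section 2 states the result and passes to conformal variables. Section 3 establishes monotonicity properties of the extreme wave. In Section 4 we attach a complex amplitude to each crest of a solution of the linearized problem, and show that the amplitudes of all Floquet solutions lie in one narrow sector. Section 5 shows that the amplitude of a slightly rounded crest moves along a logarithmic spiral. The resulting lattice problem is solved in Section 6, and Section 7 turns its solutions into water waves.

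Let us comment on related work. With surface tension and finite depth, a centre manifold gives multi-pulse waves of small amplitude [BGT]. That reduction is unavailable in deep water, where the essential spectrum of the spatial problem fills the real line [BI]. For pure gravity, non-symmetric waves have been constructed in finite depth with the help of vorticity [KL, WYZ].

The spiral was found by formal matching in [LF]. The rigorous work closest to our Section 5 is that of Li and Yang [LY], who compare two steep Stokes waves and identify the limiting shape of the crest. We also use Lewy's continuation [Le], as do Plotnikov and Toland [PT], together with Plotnikov's form of the linearized problem [P2] and the anti-integrable limit of [AA]. Among the results quoted below, Kobayashi's uniqueness theorem [Ko] is computer-assisted. Our own estimates require only values of elementary functions.

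## 2. Reformulation and main result

By scaling we take $g=1/3$. Let $\zeta=s+it$ range over the upper half-plane. Let $\mathcal C$ be the Hilbert transform, with $\mathcal C\cos=\sin$, and let $|D|=\mathcal C\partial_s$.

Suppose that $G$ is bounded and holomorphic, with boundary values $\tau-3i\theta$, where $|\theta|<\pi/4$. Put $F=e^{G/3}$ and $Q=e^\tau$. A primitive $z=X-iY$ of $1/F$ maps the half-plane conformally onto the region below a graph. If

$$Q'=\sin\theta,\tag{2.1}$$

the primitive can be chosen so that $Y=-\frac32Q^{2/3}$ on the boundary. Then $\psi=-t$ solves (1.1), provided that $F\to c$ uniformly as $t\to\infty$.

We call a holomorphic function *even* if its real part is even in $s$ and its imaginary part is odd, and *odd* in the opposite case. For even $2\pi$-periodic $G$ with $Q(0)=\varepsilon$, equation (2.1) is Nekrasov's equation

$$\theta(s)=\frac1{3\pi}\int_0^\pi\log\left|\frac{\sin\frac12(s+s')}{\sin\frac12(s-s')}\right|\frac{\sin\theta(s')}{\varepsilon+\int_0^{s'}\sin\theta}\,ds'.\tag{2.2}$$

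We use the following known facts.

1. The maximal continuum of positive solutions of (2.2) that bifurcates from the flat surface contains solutions with arbitrarily small $\varepsilon>0$ [KN]. On it $0<\theta<0.5434$ in $(0,\pi)$ [Am]. We call these solutions Stokes waves.
2. As $\varepsilon\to0$ they converge, locally uniformly on $(0,\pi]$, to the unique positive solution $\theta_0$ with $\varepsilon=0$ [To, Ko].
3. The function $\theta_0$ decreases from $\pi/6$ to $0$ on $(0,\pi]$ [AFT, P1, PT], and $\theta_0=\pi/6+O(s^{0.802})$ [AF].

Let $\eta_0$ be the profile of this extreme wave, with a crest at $X=0$. Let $L$ be its wavelength and $c=F_0(i\infty)$ its speed.

**Theorem 2.1.** *There is an integer $N\ge1$ such that, for every $\epsilon>0$, there are $0<d_1<d_2<\epsilon$ with the following property. For every $\omega\in\{0,1\}^{\mathbb Z}$, problem (1.1) has a smooth solution of speed $c$, with $\sup\eta<0$ and $|\eta'|<1$, and there are points $X_j$, $j\in\mathbb Z$, such that*

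$$|X_{j+1}-X_j-L|<\epsilon,\qquad|\eta(X_j+\cdot)-\eta_0|<\epsilon\ \text{ on }[-L,L],$$

$$\max_{|X-X_j|\le L/2}\eta\ \begin{cases}\ge-d_1&\text{if }j=Ni\text{ and }\omega_i=1,\\ \le-d_2&\text{otherwise.}\end{cases}$$

*If $\omega$ has period $p$, then $\eta$ has period $X_{Np}-X_0$. The profiles are bounded in $C^2(\mathbb R)$ independently of $\omega$.*

**Remark 2.2.** Fix a small $\epsilon$. The translates of these profiles have compact closure in $C^1_{\rm loc}$. If two profiles with $X_0=0$ differ by less than $d_2-d_1$ on a long interval, then their crests match one by one, and so do their symbols. Horizontal translation therefore has topological entropy at least $\log2/(N(L+\epsilon))$. There are also at least $2^p/p$ periodic waves with $Np$ cells per period, distinct up to translation.

## 3. On the extreme wave

In Sections 3 and 4 we omit the subscript $0$ from $\theta,Q,F,G$. Put $\sigma=\sin(\zeta/2)$. The map

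$$x+i(\pi/2-y)=\log\tan(\zeta/4)$$

takes $\{0<s<2\pi,\ t>0\}$ onto $\mathbb R\times(0,\pi/2)$. The surface becomes $y=\pi/2$, where $\sigma=\operatorname{sech}x$. The vertical lines below the crests become $y=0$. The line below the trough becomes $x=0$, where $e^{-t}=\tan^2(y/2)$.

Define

$$V=\frac{\cos\theta}{3Q}-\theta',\qquad W=2\sigma V,\qquad W_-=\frac1{\sqrt3},\qquad W_+=W|_{x=0}.$$

The function $\phi_0=-\operatorname{Im}F$ is positive for $x<0$, vanishes on $x=0$ and on $y=0$, and solves

$$\Delta\phi=0,\qquad\phi_y=W\phi\ \text{ on }y=\pi/2.\tag{3.1}$$

**Lemma 3.1.** *The even function $W(x)$ tends exponentially to $W_-$ at infinity. For $x<0$,*

$$0\le W'\le2(W-W_-)\sqrt{\frac{W_+-W}{W_+-W_-}},\qquad\text{and}\qquad1.147\le W_+\le1.25.\tag{3.2}$$

*Moreover $\partial_x\phi_0(0,\cdot)$ is a nonzero multiple of*

$$h=\int h_n\,d\nu(n),\qquad h_n(y)=\frac{\sin y}{(1+n\cos y)^2},\tag{3.3}$$

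*where $\nu$ is a probability measure on $[0,1]$ with mean $W_+/2$.*

*Proof.* **Continuation.** On $(0,\pi)$ the function $R=Q^{2/3}$ solves $3iR'=1/F-F/R$. Continue it upwards by

$$3R_t=1/F-F/R.$$

In $\Pi=\{0<s<\pi,\ t>0\}$ we have $-\pi/6<\arg F<0$. Hence $\operatorname{Im}R$ increases and $\operatorname{Re}R$ cannot reach zero. Thus $R$ is holomorphic in $\Pi$, with values in the first quadrant. On $s=\pi$ the function $F$ is positive and decreasing, so $R$ is real and $R\ge F^2$.

Near the origin $F^3\sim-i\zeta/2$. Along small circular arcs, the equation for $R/(\zeta/2)^{2/3}$ is a small perturbation of one solved by the constant $1$. So $R\sim(\zeta/2)^{2/3}$ in the closed quadrant, and $R$ extends to $s=0$. Since $e^{2i\theta}=R/F^2$, the function $\theta$ extends boundedly and holomorphically to a half-disc. Cauchy's estimates and interpolation with fact 3 give

$$\theta'=O(s^{-1/5}).\tag{3.4}$$

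This implies the exponential convergence of $W$.

**The line $s=0$.** Write there $F=(t/2)^{1/3}/\lambda$ and $R=(t/2)^{2/3}w$. Since $\operatorname{Re}F^3>0$, the Schwarz–Pick lemma gives $F_t/F\le1/(3t)$. Thus $\lambda$ is nondecreasing, with $\lambda(0+)=1$, and

$$\tfrac32t\,w_t=\lambda-\frac1{\lambda w}-w,\qquad w(0+)=e^{i\pi/3}.$$

We claim that

$$2\lambda\operatorname{Re}(1/w)\ge1,\qquad\arg w\le\pi/3.\tag{3.5}$$

Let

$$\Psi_\lambda(w)=\frac{\lambda|w|^2-\lambda^2\operatorname{Re}w+1}{\operatorname{Im}w},\qquad\mathcal D_\lambda=\{\operatorname{Im}w>0,\ \Psi_\lambda\le\sqrt3\}.$$

This is the disc with centre $\lambda/2+i\sqrt3/(2\lambda)$ and radius $(d^2-1/\lambda)^{1/2}$, where $4\lambda^2d^2=\lambda^4+3$. Because $3\le2\lambda+\lambda^{-2}$, it lies in the disc $|w|^2\le2\lambda\operatorname{Re}w$. There $\partial_\lambda\Psi_\lambda\le0$, so the discs $\mathcal D_\lambda$ increase from $\mathcal D_1=\{e^{i\pi/3}\}$.

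For constant $\lambda$, differentiation along the flow gives

$$\tfrac32t\,\partial_t\Psi_\lambda=-\frac{\lambda\,|w^2-\lambda w+1/\lambda|^2}{|w|^2\operatorname{Im}w}\le0.$$

If $re^{i\pi/3}\in\mathcal D_\lambda$, then $\lambda r^2-\frac12(\lambda^2+3)r+1\le0$, which forces $r\ge\lambda^{-2}$. At such a point $\partial_t\arg w$ has the sign of $1-\lambda^2r\le0$. So $\mathcal D_\lambda\cap\{\arg w\le\pi/3\}$ is invariant. Approximation by step functions extends this to nondecreasing $\lambda$.

Consequently (3.5) holds for the solution which starts from $e^{i\pi/3}$ at a time $t_1>0$. The flow consists of holomorphic self-maps of the upper half-plane, so it does not increase hyperbolic distances. Letting $t_1\to0$ proves the claim.

**Integral representations.** The variable $\sigma^2$ maps $\Pi$ onto the upper half-plane and $s=0$ onto the negative axis. Consider

$$\log(\sigma/Q)=\log\sigma-\tfrac32\log R,\qquad W=\frac{2\sigma}{3RF}-\frac{2i\sigma F'}F.$$

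Both functions are real on the positive axis. By (3.5), both have nonnegative imaginary part on the negative axis.

The imaginary part of the first is bounded, hence nonnegative in $\Pi$. It follows that $\arg(\sigma/RF)\in[0,2\pi/3]$. Since $\sigma F'/F$ is bounded, $\operatorname{Im}W$ is bounded below, hence also nonnegative. Nevanlinna's representation now gives finite positive measures on $(0,1]$ with

$$\log\frac\sigma Q=\int f_n\,d\nu_1,\qquad W-W_-=\int f_n\,d\nu_2,\qquad f_n=\frac{\sigma^2}{n^2+(1-n^2)\sigma^2}=\frac1{1+n^2\sinh^2x}.$$

For $x<0$ we have $0\le f_n'\le2f_n\sqrt{1-f_n}$. Since $f\sqrt{1-f}$ is concave, Jensen's inequality yields the first part of (3.2).

**The value of $W_+$.** Taking conjugate functions in the formula for $\log(\sigma/Q)$, we find

$$\theta^\flat:=\frac{\pi-s}6-\theta=\frac16\int\frac{n\sin s}{n^2+(1-n^2)\sigma^2}\,d\nu_1\ge0.$$

Put $\rho=Q(\pi)$ and $j=\frac13\int n\,d\nu_1$. Then $\nu_1$ has mass $\log(1/\rho)$, and

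$$W_+=\frac2{3\rho}+\frac13-j,\qquad\int_0^\pi\theta^\flat=\frac13\int\kappa\,d\nu_1,\qquad\kappa(n)=\frac{2n\log(1/n)}{1-n^2}.$$

Here $n\le\kappa\le\min(1,\,0.7+n/2)$; the maximum of $\kappa-n/2$ is $0.676\ldots$. With $\bar\rho=6-3\sqrt3=0.80384\ldots$, the identity $\rho=\int_0^\pi\sin\theta$ gives

$$\tfrac{\sqrt3}2\int_0^\pi\theta^\flat\le\bar\rho-\rho\le\int_0^\pi\theta^\flat.$$

Hence $\rho+\frac13\log(1/\rho)\ge\bar\rho$, which excludes $\rho\in[0.14,0.67]$. The first Fourier coefficient of (2.2) gives $\int_0^\pi(\sin\theta/Q-3\theta)\sin s\,ds=0$, so $\rho\ge1/\pi$. Thus $\rho>0.67$ and $j<0.134$.

From $\rho\le\bar\rho-\sqrt3j/2$ we get $W_+\ge1.162-0.107j\ge1.147$. If $\rho\ge0.73$, then $W_+<1.25$ at once. Otherwise we use

$$W_+\le\frac2{3\rho}+\frac13-2(\bar\rho-\rho)+\frac7{15}\log\frac1\rho.$$

The right side is convex in $\rho$ and is less than $1.248$ at both $0.67$ and $0.73$.

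**The function $h$.** The formula $F(\bar\zeta)=\overline{R(\zeta)/F(\zeta)}$ extends $F$ to the whole strip $0<s<\pi$, with $\operatorname{Im}F\le0$. As a function of $\varpi=e^{i\zeta}$ it is real on $(-\infty,1)$. Hence

$$-\frac{dF}{d\varpi}=\int_{[0,1]}(1-a\varpi)^{-2}\,d\nu_3(a),\qquad\nu_3\ge0.$$

Substituting $\varpi=-\tan^2(y/2)$ and $n=(1-a)/(1+a)$ gives (3.3). By (3.1), $h'(\pi/2)=W_+$, while $h_n'(\pi/2)=2n$. This identifies the mean. ∎

## 4. The linearized problem

Let $K(\xi)=\xi\tanh(\pi\xi/2)$, and define

$$K(\mu)=W_-,\qquad\mu=0.714\ldots,\qquad\alpha=\arctan\mu=0.620\ldots$$

A variation $\Phi$ of $G$, with boundary values $u-3i\vartheta$, satisfies

$$(Qu)'=\vartheta\cos\theta\quad\text{on }\mathbb R\setminus2\pi\mathbb Z.\tag{4.1}$$

Translation and dilation give the solutions $G'$ and $1-\zeta G'$. We call a solution *admissible* if near each crest, with $\zeta$ measured from that crest,

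$$\Phi=Z(-i\zeta)^{-1+i\mu}+\bar Z(-i\zeta)^{-1-i\mu}+d\,G'+\Phi_e+\Phi_o.$$

Here $d$ is real, $\Phi_e$ is even and locally of Hardy class $\mathcal H^2$, and $\Phi_o$ is odd and bounded. The number $Z\in\mathbb C$ is the *amplitude* at that crest. We also put

$$S(\Phi)=\Big(\frac Fc-\frac cF\Big)Qu\,\Big|_{\zeta=\pi}-\frac13\int_0^\infty\Big(\frac Fc-\frac cF\Big)\operatorname{Re}\Phi\,\Big|_{\zeta=\pi+it}\,dt.$$

**Theorem 4.1.** *There is a closed interval $I$ of length at most $0.6<\alpha$ with the following property. Let $\Phi$ be admissible, with amplitude $Z$ at $0$, and let it decay exponentially as $t\to\infty$, locally uniformly in $s$. Suppose that one of the following holds:*

*(a) $\Phi(\zeta+2\pi)+\Phi(\zeta-2\pi)=2\cos k\ \Phi(\zeta)$ for a real $k\notin2\pi\mathbb Z$;*

*(b) $\Phi(\zeta+2\pi)-\Phi(\zeta)\in\mathbb RG'$, and either $S(\Phi)=0$ or $Z=0$.*

*Then $Z=0$ or $\arg Z\in I+\pi\mathbb Z$. If the amplitudes vanish at all crests, then $\Phi\in\mathbb RG'$.*

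*Proof.* **Reduction to a half-strip.** Let $\dot z$ be the primitive of $-\Phi/(3F)$ which vanishes at $i\infty$. By (4.1), $\operatorname{Im}\dot z-Q^{2/3}u$ is constant between crests. It does not jump at a crest: the even part of $\Phi$ contributes an even function, $G'$ contributes a constant, and $\Phi_o$ contributes a continuous function. In case (a) the recurrence forces the constant to vanish. In case (b) we make it vanish by adding an imaginary constant to $\dot z$.

Differentiation now shows that $\phi=\operatorname{Im}(F\dot z)$ satisfies $\phi_t+V\phi=0$ on the boundary, which is (3.1). Its odd part about a crest has finite energy near that crest. Its even part satisfies $\phi_y=0$ on $y=0$, and is asymptotic as $x\to-\infty$ to

$$2\operatorname{Re}\Big(\frac{4^{i\mu}Z}{1-3i\mu}\,e^{i\mu x}\Big)\cosh\mu y.\tag{4.2}$$

Replace $\Phi$ by its even part about $0$, and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and norm of $L^2(0,\pi/2)$. We claim that, in case (a) and in case (b) with $S=0$,

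$$\langle\phi,h\rangle=0,\qquad\langle\phi,\phi_x\rangle\le0\qquad\text{at }x=0.\tag{4.3}$$

In case (a), the solution $\tilde\phi=\phi(\cdot-2\pi)-\cos k\,\phi$ is odd in $s$. On $s=\pi$ we have $\tilde\phi=(1-\cos k)\phi$ and $\tilde\phi_s=-(1+\cos k)\phi_s$. Thus (4.3) follows from Lemma B.1.

In case (b), $\phi(\cdot+2\pi)-\phi$ is a multiple of $\phi_0$, so $\phi_x(0,\cdot)$ is a multiple of $h$. Integration by parts gives $S=-\frac2c\int_0^\infty\phi\,\partial_s\phi_0\,dt$ on $s=\pi$. By Lemma B.1, the discarded odd part does not contribute to $S$. So $S=0$ implies (4.3).

**Separation of the oscillating mode.** Define $\xi(x)>0$ by $K(\xi)=W$. On $x<0$ it increases from $\mu$ to $\xi_+\in[1.2,1.3]$. Let $\mathcal A=-\partial_y^2$, with the Neumann condition at $0$ and the Robin condition (3.1) at $\pi/2$. Its first eigenvalue is $-\xi^2$, with normalized eigenfunction $e(x)$ proportional to $\cosh\xi y$. Its other eigenvalues $\varkappa^2$ solve $\varkappa\tan(\pi\varkappa/2)=-W$. Since $W\le5/4$, they exceed $(25/16)^2$.

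Write $\phi=Ae+\gamma$ with $\gamma\perp e$. Put $B=\langle\phi_x,e\rangle$, and let $\gamma_1$ be the part of $\gamma_x$ orthogonal to $e$. With $E=\|\gamma_1\|^2+\langle\mathcal A\gamma,\gamma\rangle$ we have

$$A'=B+\langle\gamma,e'\rangle,\qquad B'=-(\xi^2-\|e'\|^2)A+\langle\gamma_1,e'\rangle,\tag{4.4}$$

$$(\langle\phi,\phi_x\rangle-AB)'=E+A\langle\gamma_1,e'\rangle-B\langle\gamma,e'\rangle.\tag{4.5}$$

By (4.2) and (4.5), $r^2=\int_{-\infty}^0E\,dx$ is finite. Since $(\|\gamma\|^2)'\le\frac{16}{25}E$, we have $\|\gamma(0)\|\le0.8r$.

Let $m$ be the tangent of the angle between $h$ and $e(0)$. We prove in Appendix A that

$$\int_{-\infty}^0\frac{\|e'\|^2}{\xi^2}\,dx\le0.05,\qquad\xi_+m\le0.375.\tag{4.6}$$

Let $(A_1,B_1)$ and $(A_2,B_2)$ solve (4.4) with $\gamma=\gamma_1=0$, and take the values $(0,1)$ and $(1/\xi_+,0)$ at $x=0$. For such solutions, $H=B^2+\xi^2A^2$ obeys $H'\ge-\|e'\|^2H/\xi$. Any combination of the two with a unit vector of coefficients therefore has

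$$H\le e^{1.3\cdot0.05}<1.07\qquad\text{for }x<0.\tag{4.7}$$

Write $(A,B)=p_1(A_1,B_1)+p_2(A_2,B_2)$. Variation of constants and (4.7) give $|p'|\le\xi_+\|e'\|\sqrt{1.07E}/\xi$. By (4.6),

$$\int_{-\infty}^0|p'|\,dx\le0.301\,r.$$

Put $a=p(-\infty)$. The last two terms of (4.5) equal $-(p_1p_2'-p_2p_1')/\xi_+$. Integration yields

$$\xi_+\langle\phi,\phi_x\rangle|_{x=0}=a_1a_2+\xi_+r^2+2\int_{-\infty}^0p_2p_1'\,dx.\tag{4.8}$$

**The sector.** Assume (4.3). Then $|p_2(0)|\le\xi_+m\|\gamma(0)\|\le0.3r$. Put

$$M=0.3r+\int|p_2'|\ge\sup|p_2|,\qquad l=\int|p_1'|,\qquad\beta=\frac{0.4}{\xi_+}\le\frac13.$$

Then

$$M^2+2\beta Ml\le\big(0.3+0.301\sqrt{1+\beta^2}\big)^2r^2\le0.39r^2.$$

By (4.3) and (4.8),

$$-\beta a_1a_2\ge0.4r^2-2\beta Ml\ge a_2^2+0.01r^2.$$

So either $\phi=0$, or $a_1\neq0$ and $0\le-a_2/a_1\le\beta$.

As $x\to-\infty$ we have $A_j=\operatorname{Re}(Z_je^{i\mu x})+o(1)$. The Wronskian and (4.7) give $\mu|\operatorname{Im}\bar Z_1Z_2|=1/\xi_+$ and $\mu^2|Z_2|^2\le1.07$. By (4.2), $Z$ is a fixed nonzero multiple of $a_1Z_1+a_2Z_2$. As $v$ runs over $[0,\beta]$, the argument of $Z_1-vZ_2$ changes by at most

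$$\frac{\beta|Z_2|^2}{|\operatorname{Im}\bar Z_1Z_2|}\le\frac{0.4\cdot1.07}\mu<0.6.$$

This defines $I$.

**Zero amplitudes.** It remains to treat case (b) with $Z=0$. Then $a=0$ and $|p|\le0.301r$, so (4.8) gives $\langle\phi,\phi_x\rangle\ge0.8r^2$ at $x=0$. But $\phi_x$ is parallel to $h$ there, so

$$\langle\phi,\phi_x\rangle\le|AB|+m|B|\,\|\gamma\|\le0.2r^2.$$

Again $\phi=0$.

If all amplitudes vanish, the original $\phi$ is therefore odd about every crest. By Lemma B.1 it is a multiple of $\phi_0$. Hence $\dot z\in\mathbb R+\mathbb R/F$ and $\Phi\in\mathbb RG'$. ∎

Let $\|f\|_*^2=\int_0^\infty s^{8/5}f^2\,ds$. On odd functions $\mathcal C$ is the Mellin multiplier $s^p\mapsto\cot(\pi p/2)s^p$, for $-2<\operatorname{Re}p<0$. Plancherel's theorem on the lines $\operatorname{Re}p=-1/2$ and $\operatorname{Re}p=-13/10$ gives, for odd $f$,

$$\int_0^\infty f\,\mathcal Cf\le0,\qquad\int_0^\infty s^{8/5}f\,\mathcal Cf\ge0,\qquad\tfrac12\|f\|_*\le\|\mathcal Cf\|_*\le\|f\|_*.\tag{4.9}$$

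Let $\mathbb E$ be the space of even $2\pi$-periodic $\Phi$, recovered from $\vartheta$ and $\Phi(i\infty)$ by the Schwarz integral, with norm

$$\|s^{4/5}\vartheta\|_{L^2(0,\pi)}+|\Phi(i\infty)|.$$

If $\chi$ is an even cut-off at the origin, the commutator $[\mathcal C,\chi]$ has a smooth kernel. Hence

$$3\mathcal C(\chi\vartheta)=\chi u+\mathsf r,\qquad(1+s^2)(|\mathsf r|+|s\mathsf r'|)\le C\|\Phi\|_{\mathbb E},\tag{4.10}$$

and $\mathsf r$ depends compactly on $\Phi$.

**Lemma 4.2.** *Every solution of (4.1) in $\mathbb E$ is admissible, and is determined by its amplitude $Z$. We denote it by $\Phi_Z$.*

*Proof.* By (3.4), (4.1) and (4.10), the function $\frac32(s\,\mathcal C(\chi\vartheta))'-\frac{\sqrt3}2\chi\vartheta$ has finite norm both in $L^2$ and in $\|\cdot\|_*$. The corresponding symbol is $\frac32(1+p)\cot(\pi p/2)-\frac{\sqrt3}2$. Its only zeros with $-13/10\le\operatorname{Re}p\le-1/2$ are the simple zeros $-1\pm i\mu$. Shifting the contour gives admissibility.

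If $Z=0$, Theorem 4.1(b) shows that the even function $\Phi-\Phi(i\infty)(1-\zeta G')$ vanishes. Periodicity then gives $\Phi=0$. ∎

## 5. Almost highest waves

For a Stokes wave put $L_\varepsilon u=(Qu)'+\frac13\cos\theta\;\mathcal Cu$. In this section $\|\cdot\|$ is the norm of $L^2(0,\pi)$.

**Lemma 5.1.** *There is $s_*>0$ such that every Stokes wave has $Q\ge s/4$ on $[0,s_*]$. For small $\varepsilon$, every even periodic $u\in H^1$ with $u(0)=0$ satisfies $\|u\|\le C\|L_\varepsilon u\|$, with $C$ independent of the wave.*

*Proof.* On $(0,\pi)$ we have $|D|\theta=\sin\theta/(3Q)\ge0.317\,\theta/Q$. Since $\theta>0$, the ground state inequality gives

$$0.317\int_0^\pi\frac{f^2}Q\le\int_0^\pi f\,|D|f\qquad\text{for odd periodic }f.$$

Suppose $Q(s_0)<s_0/4$ along a sequence of waves with $s_0\to0$. Then $Q\le s_0/4+0.52(s-s_0)_+$. Take $f=v/(1+v^2)$, where $v=\tan(s/2)/\tan(s_0/2)$. By conformal invariance the right side is $\pi/8<0.393$. The lower limit of the integral on the left is at least

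$$4\int_0^1\frac{v^2\,dv}{(1+v^2)^2}+\int_0^1\frac{v\,dv}{(1+v^2)^2(0.52-0.27v)}\ge0.570+0.683,$$

by Jensen's inequality in the second term. As $0.317\cdot1.253>0.397$, this is a contradiction.

For $\varepsilon/2\le s\le s_*/24$ it follows that $Q(24s)\ge2Q(s)$. By (2.2), $\theta$ has a positive lower bound on this interval, independent of the wave. Moreover, the subharmonic function $\frac12|F|^2+gY$ attains its maximum on the surface. Therefore $\theta'\le\cos\theta/(3Q)$, and

$$(Q\cos\theta)'\ge\tfrac23\sin\theta\cos\theta.$$

Suppose now that $\varepsilon\to0$, $\|u\|=1$ and $\|L_\varepsilon u\|\to0$. By Lemma 4.2, $u\to0$ weakly. Since $Qu$ is bounded in $H^1$, the convergence is locally uniform on $(0,\pi]$.

Take $\chi$ supported in $|s|<s_*/24$, and multiply $L_\varepsilon u$ by $\chi^2u/\cos\theta$. By (4.9) and (4.10),

$$\int_0^\pi\chi^2\,\frac{(Q\cos\theta)'}{2\cos^2\theta}\,u^2\le o(1).$$

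So $u\to0$ in $L^2(\varepsilon/2,\pi)$. On $(0,\varepsilon/2)$ we have $|u|\le\sqrt s/\varepsilon$, which contributes at most $1/8$ to $\|u\|^2$. This is a contradiction. ∎

Positivity of $\theta$ is an open condition, by Hopf's lemma. Lemma 5.1, compactness and the implicit function theorem thus give a smooth family of Stokes waves $G_\varepsilon$, $0<\varepsilon\le\varepsilon_0$.

**Theorem 5.2.** *There are $\varepsilon_n,\delta_n\to0$ and $Z_*\ne0$ such that*

$$(G_{\lambda\varepsilon_n}-G_0)/\delta_n\to\Phi_{Z(\lambda)},\qquad Z(\lambda)=\lambda^{1-i\mu}Z_*.$$

*The convergence is weak in $\mathbb E$, smooth away from the crests, and uniform for $\lambda$ in compact subsets of $(0,\infty)$.*

*Proof.* Write $G_\varepsilon-G_0=u-3i\vartheta$ and $v=Q_\varepsilon-Q_0$. Let $\delta=\|G_\varepsilon-G_0\|_{\mathbb E}$, which tends to $0$. Then $v'=\bar c\,\vartheta$, where $\bar c$ is the mean of the cosine between $\theta_0$ and $\theta_\varepsilon$. Bootstrapping in this equation bounds $(G_\varepsilon-G_0)/\delta$ in $C^\infty$ away from the crests. All weak limits solve (4.1).

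**No weak limit is zero.** Suppose one is, and take $\chi$ with small support. On that support $u\ge-\log2$ by Lemma 5.1, $Q_0/s\ge Q_0'\ge0.47$, and $|\bar c-0.91|\le0.05$. We have the identity

$$uv'=\big(Q_0(ue^u-e^u+1)\big)'+Q_0'(e^u-1-u).$$

For $u\ge-\log2$ we also have

$$\tfrac85(ue^u-e^u+1)-(e^u-1-u)=u^2\int_0^1\big(\tfrac{13}5r-1\big)e^{ru}\,dr\ge0.108\,u^2.$$

Integration by parts gives

$$\int_0^\pi\chi^2s^{8/5}uv'\le-\tfrac1{20}\|\chi u\|_*^2+o(\delta^2).$$

On the other hand, (4.9) and (4.10) give $\|\chi\vartheta\|_*\le\frac23\|\chi u\|_*+o(\delta)$, and then

$$\int_0^\pi\chi^2s^{8/5}u\,\bar c\,\vartheta\ge-\tfrac1{30}\|\chi u\|_*^2-o(\delta^2).$$

Hence $\|\chi\vartheta\|_*=o(\delta)$. The rest of the norm in $\mathbb E$ is also $o(\delta)$, which is absurd.

By Lemma 4.2 we may therefore choose $\varepsilon_n$, with $\delta_n=\delta(\varepsilon_n)$, so that the assertion holds for $\lambda=1$.

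**Dependence on $\lambda$.** Put

$$y_\varepsilon=(\varepsilon\partial_\varepsilon+\sin s\,\partial_s)\tau_\varepsilon-\cos s,\qquad y_0=\tau_0'\sin s-\cos s.$$

For $\varepsilon\ge0$, differentiation of (2.1) gives $y_\varepsilon(0)=0$ and $L_\varepsilon y_\varepsilon=(Q_\varepsilon-\frac13\cos\theta_\varepsilon)\sin s$. Hence

$$L_\varepsilon(y_\varepsilon-y_0)=v\sin s-(vy_0)'-\tfrac13(\cos\theta_\varepsilon-\cos\theta_0)(\sin s+\mathcal Cy_0).$$

By (3.4), the functions $y_0$, $sy_0'$ and $\mathcal Cy_0=-(3\theta_0'+1)\sin s$ are $O(s^{4/5})$. Hardy's inequality bounds the right side by $C\delta$ in $L^2$. By Lemma 5.1,

$$\|(\varepsilon\partial_\varepsilon+\sin\zeta\,\partial_\zeta)(G_\varepsilon-G_0)\|_{\mathcal H^2}\le C\delta(\varepsilon).$$

The flow of $\sin\zeta\,\partial_\zeta$ is given by $\tan(M_\lambda/2)=\lambda\tan(\zeta/2)$. It acts boundedly on $\mathbb E$ and on $\mathcal H^2$. Gronwall's inequality gives $\delta(\lambda\varepsilon_n)\le C\delta_n$, and

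$$\|(G_{\lambda\varepsilon_n}-G_0)\circ M_\lambda-(G_{\varepsilon_n}-G_0)\|_{\mathcal H^2}\le C\delta_n.$$

If $\lambda_n\to\lambda$, every weak limit of $(G_{\lambda_n\varepsilon_n}-G_0)/\delta_n$ thus has an amplitude $Z$ with $\lambda^{-1+i\mu}Z=Z_*$. Lemma 4.2 identifies the limit. ∎

In particular, $\Phi_Z$ exists for every $Z\in\mathbb C$, by real linearity.

## 6. A lattice problem on the spiral

Let $\Gamma=\{Z(\lambda):\lambda>0\}$. Let $\varphi$ be a real, even, $2\pi$-periodic function, Hölder continuous with every exponent below $1$. Functions of $\varphi(D)$ denote Fourier multipliers on $\ell^\infty(\mathbb Z)$; their kernels are summable by Bernstein's theorem. For a real constant $\varkappa$, consider

$$\cos\varphi(D)\operatorname{Im}Z-\sin\varphi(D)\operatorname{Re}Z=\varkappa,\qquad Z\in\Gamma^{\mathbb Z}.\tag{6.1}$$

Suppose $T$ is not a value of $\varphi$ modulo $\pi$, and write $Z=e^{iT}(p-iq)$. Applying an invertible multiplier, and rescaling $\varkappa$, turns (6.1) into

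$$p-m(D)q=\varkappa,\qquad m=\cot(T-\varphi).\tag{6.2}$$

Call $\varphi$ *chaotic* if there are $N$, $\varkappa$, numbers $r_1<r_2$, and solutions $Z^\omega$ for all $\omega\in\{0,1\}^{\mathbb Z}$, such that:

- all $Z^\omega_j$ lie in one compact arc, and the linearizations of (6.1) at the $Z^\omega$ have uniformly bounded inverses on $\ell^\infty$;
- $|Z_j^\omega|\le r_1$ if $j=Ni$ and $\omega_i=1$, and $|Z_j^\omega|\ge r_2$ otherwise;
- shifting $\omega$ by one place shifts $Z^\omega$ by $N$ places.

**Theorem 6.1.** *If the oscillation $\Delta$ of $\varphi$ is less than $\alpha$, then $\varphi$ is chaotic.*

*Proof.* After a reflection we may assume that the tangent to $\Gamma$ at $Z$ has argument $\arg Z+\alpha$.

A constant $\varphi$ is chaotic, with $N=1$ and $\varkappa=0$. Indeed, the sites decouple, and a line through the origin cuts $\Gamma$ transversally infinitely often. By the implicit function theorem and Bernstein's theorem, every $\varphi$ with sufficiently small $C^\gamma$ seminorm, $\gamma>1/2$, is chaotic. The threshold does not depend on the nearby constant, because rotating $\Gamma$ is the same as dilating it.

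For general $\varphi$, choose $Z^\circ\in\Gamma$ with argument $\varphi(\pi)$, and take $T=\varphi(\pi)+\alpha$. Then

$$0<\alpha-\Delta\le T-\varphi<2\alpha<\pi/2.$$

The sequence equal to $0$ at even sites and to $Z^\circ$ at odd sites satisfies (6.2) with some constant $\varkappa^\circ$, since its alternating part is annihilated. Near $Z^\circ$ the spiral has the form $q=q^\circ+O((p-p^\circ)^2)$.

Let $\delta=e^{-2\pi n/\mu}$ with $n$ a large integer, so that $\delta\Gamma=\Gamma$. Set

$$Z_{2j}=\delta\tilde Z_j,\qquad p_{2j+1}=p^\circ+\delta w_j,\qquad\varkappa=\varkappa^\circ+\delta\tilde\varkappa.$$

If $m_j$ is the kernel of $m(D)$, then (6.2) becomes

$$\tilde p_j-\sum_lm_{2(j-l)}\tilde q_l=\tilde\varkappa+O(\delta),\qquad w_j-\sum_lm_{2(j-l)+1}\tilde q_l=\tilde\varkappa+O(\delta).$$

The errors are $O(\delta)$ in $C^1$ on bounded sets. For $\delta=0$ the system is triangular. Its first equation is (6.2) for the function $\tilde\varphi$ defined by

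$$\cot(T-\tilde\varphi(k))=\tilde m=\tfrac12(m^1+m^2),\qquad m^1=m(k/2),\quad m^2=m(k/2+\pi).$$

By the implicit function theorem, if $\tilde\varphi$ is chaotic, then so is $\varphi$, with $N$ doubled.

The range of $\tilde\varphi$ lies in that of $\varphi$, so the step can be repeated. The partial derivatives of $\tilde\varphi(k)$ with respect to $\varphi(k/2)$ and $\varphi(k/2+\pi)$ are positive. Since $m^1,m^2>0$, their sum is

$$\frac{1+\frac12\big((m^1)^2+(m^2)^2\big)}{1+\tilde m^2}\le\frac{1+2\tilde m^2}{1+\tilde m^2}\le2-\sin^2(\alpha-\Delta).$$

Each step thus multiplies the $C^\gamma$ seminorm by at most $2^{-\gamma}(2-\sin^2(\alpha-\Delta))$. This is less than $1$ for $\gamma$ close to $1$. After finitely many steps we reach a chaotic function. ∎

## 7. Construction of the waves

Let $\lambda_j$, $j\in\mathbb Z$, range over a fixed compact subinterval of $(0,\infty)$. Let $Q^j,\theta^j,\tau^j$ belong to the Stokes wave with $\varepsilon=\lambda_j\varepsilon_n$, and let $b^j$ be the primitive of $\theta^j$ with mean zero.

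Choose a smooth partition of unity $\chi_j=\chi_0(\cdot-2\pi j)$, where $\chi_0$ has compact support and equals $1$ on $[-2,2]$. Choose smooth $\rho_0,\rho_1,\rho_2\ge0$ of integral $1$, supported in disjoint subintervals of $(2,3)$. We write $H^k_{\rm ul}$ for the uniformly local Sobolev spaces.

The unknown is $U=(\beta,\ell,a^1,a^2)\in\mathbb X$. Here $\beta\in H^2_{\rm ul}$ satisfies $\beta'(2\pi j)=0$ for all $j$, and $\ell,a^1,a^2\in\ell^\infty$. Put

$$b=\sum\chi_jb^j+\beta,\qquad H'=1+\sum\ell_j\rho_0(\cdot-2\pi j).$$

The change of variable $H$ allows the crests to drift. Let $B$ be the bounded harmonic extension of $b\circ H^{-1}$, and set

$$P=-(B_t+iB_s),\qquad F=ce^P.$$

The boundary values at the point $H(s)$ are

$$\theta=\frac{b'}{H'},\qquad\tau=\log Q=3\log c+\frac3{H'}\Big(|D|b-\frac1\pi\int k_\ell(s,s')b(s')\,ds'\Big),$$

where $k_\ell=\partial_s\partial_{s'}\log\frac{H(s)-H(s')}{s-s'}$. This kernel is smooth and depends analytically on small $\ell\in\ell^\infty$. It is $O((1+|s-s'|)^{-2})$, together with its derivatives.

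To avoid a degeneracy at long wavelengths we use two first integrals,

$$J^\pm=\frac{3c^{\mp1}}{3\pm1}\,Q^{1\pm1/3}-b\mp\operatorname{Re}\int_0^\infty\big(e^{\pm P}-1\mp P\big)(H(s)+it)\,dt.$$

The integrals converge because $P=O(1/t)$. The Cauchy–Riemann equations give

$$(J^\pm)'=(Q^{1/3}/c)^{\pm1}(Q'-H'\sin\theta).\tag{7.1}$$

Let $J_0^\pm$ be their constant values for the extreme wave. On the cell $|s-2\pi j|<\pi$, define

$$\mathcal N_j=\tau-\tau^j-\log\Big(1+\frac1{Q^j}\int_{2\pi j}^s\Big[H'\sin\theta-\sin\theta^j+\sum_{i=1}^2a_j^i\rho_i(\cdot-2\pi j)\Big]\Big).$$

Finally, set

$$\mathcal F_n(U)=\big(\mathcal N_j,\ J^\pm(2\pi j+\pi)-J^\pm_0\big)_j\in\mathbb Y=\ell^\infty\big(H^1(-\pi,\pi)\times\mathbb R^2\big).$$

Let $\mathbf e\in\mathbb Y$ have all $J^+$ components equal to $1$ and all other components zero.

*Every small solution of $\mathcal F_n(U)\in\mathbb R\mathbf e$ gives a water wave.* Indeed, $\mathcal N_j=0$ means that $Q'-H'\sin\theta=\sum_ia_j^i\rho_i(\cdot-2\pi j)$ on the $j$th cell. By (7.1), this function is orthogonal there to both $Q^{1/3}$ and $Q^{-1/3}$. Now $Q$ is close to $Q_0$, which is strictly increasing on $(2,3)$. Hence $a^1_j=a^2_j=0$, and (2.1) holds.

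Let $\mathcal L$ be the derivative in $U$, at $U=0$, of the same formulas with every Stokes wave replaced by the extreme wave. For $Z\in\ell^\infty(\mathbb C)$, let $\mathcal KZ$ be their variation when $U=0$ and the $j$th wave varies by $\Phi_{Z_j}$. This belongs to $\mathbb Y$, because $b-b^j$ vanishes near the $j$th crest when $U=0$. Let $\|U\|_w$ be the norm of $\mathbb X$ with $H^2_{\rm ul}$ replaced by $H^1_{\rm ul}$.

**Lemma 7.1.** *The following statements hold uniformly in $(\lambda_j)$ and in large $n$, with $Z_j=Z(\lambda_j)$.*

*(i) The maps $\mathcal F_n$ are bounded in $C^2$ on a fixed ball, and $\mathcal F_n(0)=\delta_n\mathcal KZ+o(\delta_n)$.*

*(ii) If $U_n$ is bounded and converges weakly on each cell to $U$, then $D\mathcal F_n(0)U_n\to\mathcal LU$ in the same sense.*

*(iii) Every convex combination $\mathcal M$ of $D\mathcal F_n(0)$ and $\mathcal L$ satisfies $\|U\|\le C(\|\mathcal MU\|+\|U\|_w)$.*

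*Proof.* Consider the crest at $0$. Near it $H'=1$ and $\theta=\theta^0+\beta'$. By Hardy's inequality, the map

$$\beta\mapsto s^{-1}\big(\sin(\theta^0+\beta')-\sin\theta^0\big)\in L^2$$

is smooth, with uniform bounds. Since $Q^0\ge|s|/4$, the operator $\mathcal Tf=(Q^0)^{-1}\int_0^sf$ satisfies, near the crest,

$$\|\mathcal Tf/s\|_{L^2}\le4\cdot\tfrac23\|f/s\|_{L^2},\qquad\|\mathcal Tf\|_{H^1}\le C\|f/s\|_{L^2}.$$

The operator $|D|$ is bounded from $H^2_{\rm ul}$ to $H^1_{\rm ul}$. In all remaining terms the Stokes waves enter only through their values away from the crests, or through integrals against smooth kernels. Thus (i) and (ii) follow from Theorem 5.2.

For (iii), write the first component near the crest as

$$3\mathcal C\beta'=\mathcal T(\beta'\cos\theta^0)+f,$$

or with the corresponding convex combination on the right. Here $\|f\|_{H^1}\le C\Lambda$, where $\Lambda=\|\mathcal MU\|+\|U\|_w$. If $w(0)=0$, then $\mathcal C(w/s)=(\mathcal Cw-\mathcal Cw(0))/s$. Applying this to $w=\chi\beta'$, with a cut-off $\chi$ of small support, we obtain

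$$3\|\chi\beta'/s\|_{L^2}\le\tfrac83\|\chi\beta'/s\|_{L^2}+C\Lambda.$$

So $|D|\beta$ is bounded by $C\Lambda$ in $H^1$ on every cell. Ellipticity gives (iii). ∎

**Lemma 7.2.** *Fix $T\notin I+\pi\mathbb Z$. The operator $(U,\mathsf a)\mapsto\mathcal LU-\mathcal K(\mathsf ae^{iT})$ is an isomorphism from $\mathbb X\times\ell^\infty(\mathbb R)$ onto $\mathbb Y$. There are a constant $c_*\ne0$ and a function $\varphi$ as in Section 6, with values in $I$, such that the solution of*

$$\mathcal LU+\mathcal K(Z-\mathsf ae^{iT})=\varkappa\mathbf e,\qquad Z=e^{iT}(p-iq),$$

*has*

$$\mathsf a=p-\cot(T-\varphi(D))\,q-c_*\varkappa.\tag{7.2}$$

*Proof.* Subtracting $\sum\beta(2\pi j)\chi_j$ from $\beta$ identifies $\mathbb X$ with $\ell^\infty(H_0^2(0,2\pi)\times\mathbb R^4)$. Then $\mathcal L$ and $\mathcal K$ are convolutions with operator-valued kernels of size $O(j^{-2})$. This follows from the decay of $k_\ell$, of the kernel of $|D|$, and of the gradient of the Poisson kernel; in $J^\pm$ the last is multiplied by $e^{\pm P_0}-1=O(e^{-t})$. The symbols are therefore Hölder continuous in the Floquet exponent $k$, with every exponent below $1$.

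Complexify the spaces, and fix $k$. Estimate (iii) persists when $\mathcal T$ is multiplied by a factor in $[0,1]$. We may therefore compute the Fredholm index with $\mathcal T$ deleted, and $|D|$ has index zero on Floquet functions. The condition $\beta'(0)=0$, the jump allowed at the trough, and the two integrals $J^\pm$ each lower the index by one. The unknowns $\ell,a^1,a^2,p,q$ each raise it by one. So the symbol of $(U,Z)\mapsto\mathcal LU+\mathcal KZ$ has index $1$.

Take the real part of an element of its kernel. The linearization of (7.1) gives $a^1=a^2=0$ as before. Let $\dot H$ be the variation of $H$. We choose it of Floquet type if $k\ne0$, and with $\dot H(0)=0$ if $k=0$.

The corresponding variation $\Phi$ of $3\log F$ solves (4.1) and decays exponentially in $t$. Near the $j$th crest it differs from $\Phi_{Z_j}-\dot H(2\pi j)G_0'$ by a bounded function. So it is admissible, with amplitudes $Z_j$. For $k\neq0$ it satisfies condition (a) of Theorem 4.1. For $k=0$ it is the derivative of a family with varying period, and the variation of $J^+-J^-$ is $S(\Phi)$. It then satisfies condition (b).

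If $Z=0$, then $\Phi=dG_0'$, and hence $\beta=(\dot H+d)\theta_0+\text{const}$. Since $\beta$ is continuous, $\dot H+d$ vanishes at every crest. So $\ell=0$ and $\beta$ is constant. The $J^-$ equation then gives $\beta=0$. Thus an element of the kernel is determined by its component $Z$.

The amplitudes at $0$ of the real parts form a real subspace of $\mathbb C$. By Theorem 4.1, this subspace lies in a line $e^{i\varphi(k)}\mathbb R$ with $\varphi(k)\in I$. Hence the kernel is one-dimensional and the symbol is onto. Complex conjugation shows that $\varphi$ is even.

Since $e^{iT}$ lies on none of these lines, the operator in the statement has an invertible symbol for every $k$. It is invertible by the operator-valued Wiener lemma [BP]. The inverse symbol is Hölder continuous, and therefore so is $\varphi$. Formula (7.2) follows.

If $c_*=0$, the choice $Z=0$, $\varkappa=1$ would give a solution of type (b) with zero amplitudes and $S(\Phi)=1$. But then $\Phi\in\mathbb RG_0'$, and $S(G_0')=0$. ∎

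*Proof of Theorem 2.1.* By Theorems 4.1 and 6.1, the function $\varphi$ is chaotic. Choose $\varkappa$ so that (7.2) vanishes at all the sequences $Z^\omega$. Let $\lambda^\omega$ be their parameters on $\Gamma$, and fix a compact interval which contains a neighbourhood of all the $\lambda_j^\omega$.

The operators $(U,\mathsf a)\mapsto\mathcal MU-\mathcal K(\mathsf ae^{iT})$, with $\mathcal M$ as in Lemma 7.1(iii), are uniformly bounded below for large $n$. Otherwise there would be unit vectors whose images tend to zero. By (iii), after translation, they would have a nonzero cellwise weak limit. By (ii), this limit would contradict Lemma 7.2. The method of continuity now shows that these operators are invertible.

By Lemma 7.1(i) and the contraction principle, the equation

$$\mathcal F_n(U)-\mathcal K(\mathsf ae^{iT})=\delta_n\varkappa\mathbf e$$

has a unique small solution $(U_n,\mathsf a_n)$, which is $O(\delta_n)$. It depends continuously on $\lambda$ and commutes with shifts. Moreover $\mathsf a_n(\lambda)/\delta_n$ converges to the function $\mathsf a(\lambda)$ in (7.2), uniformly in $\lambda$ and $j$. To see this, translate to the origin any sequence of sites where convergence fails, pass to cellwise weak limits, and use the uniqueness in Lemma 7.2.

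Let $\omega$ have period $p$, and consider on $Np$-periodic sequences the map

$$\lambda\mapsto\lambda-D\mathsf a(\lambda^\omega)^{-1}\mathsf a_n(\lambda)/\delta_n.$$

For large $n$ it maps a small $\ell^\infty$ ball about $\lambda^\omega$ into itself. Neither the radius nor the threshold for $n$ depends on $\omega$ or $p$. Brouwer's theorem gives a fixed point. There $\mathsf a_n=0$, and we obtain a periodic water wave of speed $c$.

On the $j$th cell this wave has $Q=Q^j(1+O(\delta_n))$ and $\theta=\theta^j+O(\delta_n)$. Thus $z'=Q^{-1/3}e^{i\theta}$ converges in $L^1$ to the corresponding function for the extreme wave, uniformly in $j$. This gives the estimates on the spacing and the profile, with $X_j=\operatorname{Re}z(H(2\pi j))$.

The greatest height on the $j$th cell is

$$-\tfrac32(\lambda_j\varepsilon_n)^{2/3}(1+O(\delta_n)).$$

Since $|Z(\lambda)|=\lambda|Z_*|$, the gap between $r_1$ and $r_2$ provides $d_1<d_2$, once the ball is small and $n$ is large.

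Finally, fix $n$. Then $Q$ is bounded above and below by positive constants independent of $\omega$. Bootstrapping in (2.1) bounds all derivatives uniformly. Any $\omega$ is a pointwise limit of periodic sequences, and a locally uniform limit of the corresponding waves has the required properties. ∎

## Appendix A. Two explicit estimates

We prove (4.6).

**The integral.** Put $z=\pi\xi$ and $f=\sinh z/z$. Direct computation gives

$$\|\partial_\xi e\|^2=\frac{\pi^2}4\,\frac{E}{(f+1)^2},\qquad E=\frac{f^2-1}{z^2}+f''-\frac{f+1}3.$$

For $j\ge3$, the coefficient of $z^{2j}$ in $E$ is at most $\frac2{45}+\frac1{24}<\frac1{10}$ times that in $f^2$. Hence, for $z^2\le17$,

$$\frac{(f+1)^2}{10}-E\ge\frac25-\frac{z^2}{45}-\frac{z^4}{4200}+\frac{z^6}{25200}>0.$$

So $\|\partial_\xi e\|^2\le\pi^2/40$. Next, for $\mu\le\xi\le1.3$,

$$\xi K'(\xi)=W+\tfrac\pi2\xi^2\operatorname{sech}^2(\pi\xi/2)\ge W+0.17.$$

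The second term is unimodal, so it suffices to check the endpoints.

The bound for $W'$ in (3.2) increases with $W_+$, so we may replace $W_+$ by $5/4$. Substitute $W=W_-+(5/4-W_-)v$. Since $(W_-+0.17)/(5/4-W_-)>1.11$,

$$\int_{-\infty}^0\frac{\|e'\|^2}{\xi^2}\,dx\le\frac{\pi^2}{20}\int_0^1\frac{v\sqrt{1-v}}{(1.11+v)^2}\,dv=\frac{\pi^2}{20}\Big(\frac{5.33}{\sqrt{2.11}}\operatorname{artanh}\frac1{\sqrt{2.11}}-3\Big).$$

The bracket is $0.1004\ldots$, so the result is less than $0.05$.

**The angle.** Write $\xi=\xi_+\in[1.2,1.3]$ and $n=W_+/2\in[0.57,0.625]$. Put $\hat e=\cosh\xi y/\cosh(\pi\xi/2)$. With $C=\cos y$ and $a=1+nC$,

$$\frac{h_n''}{h_n}=-1+\frac6a-\frac{6(1-n^2)}{a^2}\le\frac3{2(1-n^2)}-1\le4n^2\le\xi^2.$$

So $d=\hat e-h_n$ satisfies $d''\ge\xi^2d$, and $d=d'=0$ at $\pi/2$. Consequently

$$0\le d\le\frac{\sinh\xi(\pi/2-y)}{\sinh(\pi\xi/2)\cosh(\pi\xi/2)}.$$

The function $h_n$ is convex in $n$, and $\nu$ has mean $n$. With $b=1+C$, this gives

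$$0\le h-h_n\le(1-n)h_0+nh_1-h_n=n(1-n)\,C^2\sin y\;\frac{ab+a+b}{a^2b^2}\le\frac3{32}\sin2y.$$

In the last step we may take $a=1+C/2$, and then

$$3a^2b^2-4C(ab+a+b)=(1-C)\big(3-\tfrac94C^2\big)+\tfrac14C^3+\tfrac34C^4\ge0.$$

Both $d$ and $h-h_n$ are nonnegative, so $\|h-\hat e\|^2\le\|d\|^2+0.007$. On $[1.2,1.3]$ the following three quantities decrease, and satisfy

$$\frac{\|\sinh\xi y\|^2}{\sinh^2(\pi\xi/2)}\le0.361,\qquad\frac{\xi^2}{\|\cosh\xi y\|^2}\le0.272,\qquad\|\hat e\|^2\ge0.42.$$

The sine $\varsigma$ of the angle is at most $\|h-\hat e\|/\|\hat e\|$. Therefore

$$\xi^2\varsigma^2\le0.361\cdot0.272+\frac{1.69\cdot0.007}{0.42}<0.127,\qquad\xi^2m^2\le\frac{0.127}{1-0.127/1.44}<0.375^2.\qquad∎$$

## Appendix B. On solutions that are odd about a crest

**Lemma B.1.** *Let $\phi$ be an $H^1$ solution of (3.1) in $x<0$ which vanishes on $y=0$. Then $\langle\phi,h\rangle=0$ and $\langle\phi,\phi_x\rangle\ge0$ at $x=0$. Every $H^1$ solution in the whole strip which vanishes on $y=0$ is a multiple of $\phi_0$.*

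*Proof.* For $0\le v\le1$, put $W_v=vW+(1-v)\operatorname{sech}x$. Consider harmonic functions in $H^1$ of the whole strip with

$$\phi=0\ \text{ on }y=0,\qquad\phi_y=\Lambda W_v\phi\ \text{ on }y=\pi/2.$$

Let $\Lambda_v$ be the first eigenvalue among functions odd in $x$. The positivity of $\phi_0$ shows that $\Lambda_1=1$, and that this odd eigenvalue is simple. Hence $\Lambda_v\le1/v$, which lies below the threshold $2/(\pi vW_-)$ of the essential spectrum. For $v=0$ the eigenfunctions are $e^{-nt/2}\sin(ns/2)$, with $\Lambda=n$. So exactly one even eigenvalue lies below $\Lambda_0=2$.

No even eigenvalue can equal $\Lambda_v$. To see this, note that the possible decay rates $e^{rx}$ at $-\infty$ solve $r\cot(\pi r/2)=\Lambda_vvW_-$. The first lies in $(0,1]$ and the second in $(2,3]$. If there were two independent eigenfunctions, the standard asymptotics in a strip [KM] would give a nonzero combination that is $O(e^{2x})$, together with its gradient.

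Apply Cauchy's theorem to $e^{-2(x+iy)}(\phi_x-i\phi_y)^2$ for this combination. Taking imaginary parts and integrating by parts gives

$$\int_{\mathbb R}(e^{-2x}W_v)'\,\phi(x,\pi/2)^2\,dx=0.$$

By (3.2), $(e^{-2x}W_v)'<0$. Thus $\phi=0$, a contradiction.

By continuity, for $v=1$ there is exactly one even eigenvalue below $1$, and none equal to $1$. This proves the last assertion.

For the first two, consider on $x<0$ the form

$$\mathcal E(\phi)=\iint|\nabla\phi|^2-\int W\phi^2,$$

which equals $\langle\phi,\phi_x\rangle|_{x=0}$ on solutions. Since $\phi_0$ vanishes on $x=0$, Green's identity gives $\mathcal E(\phi_0)=\mathcal E(\phi,\phi_0)=0$, and also $\langle\phi,h\rangle=0$. If $\mathcal E(\phi)<0$, the form would be nonpositive on the two-dimensional span of $\phi$ and $\phi_0$. Even reflection would then give two even eigenvalues not exceeding $1$, which is impossible. ∎
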